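\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\G}{\mathcal G}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\tg}{\widetilde\gamma}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Ratio limits for minor-closed classes of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Graph minor, growth constant, smooth class, Poisson sum}

\begin{abstract}
Let $g_n$ and $u_n$ be the numbers of labelled and unlabelled graphs with $n$ vertices in an
infinite proper minor-closed class. We prove that both ratios
$$
\frac{g_n}{ng_{n-1}}\qquad\mbox{and}\qquad\frac{u_n}{u_{n-1}}
$$
have finite limits as $n\to\infty$. No condition on the excluded minors is needed.
In particular, $(g_n/n!)^{1/n}$ converges, as conjectured by Bernardi, Noy and Welsh.
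\end{abstract}

\maketitle

\section{Introduction}

Counting the graphs of large order that have a given property is one of the oldest tasks of
combinatorics. For properties inherited by minors, exact asymptotics are available only in
special cases, and even the regularity of the counting sequences has been in question.

Our graphs are finite and simple. A class $\G$ is {\it minor-closed} if it is closed under
isomorphism, deletion of vertices and edges, and contraction of edges. It is {\it proper} if some
graph does not belong to it. Let $\G_n$ be the set of its members with vertex set $\{1,\dots,n\}$,
let $u_n$ be the number of their isomorphism types, and put
$$
a_n=\frac{|\G_n|}{n!}\,.
$$
For a proper class both sequences grow at most exponentially (\cite{NSTW}, \cite{AFS}). One then asks whether
\begin{equation}\label{root}
a_n^{1/n}\to\gamma
\end{equation}
for a constant $\gamma$, and whether the class is {\it smooth}, that is,
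\begin{equation}\label{ratio}
\frac{a_{n+1}}{a_n}\to\gamma\,.
\end{equation}
The second relation is the stronger one, and it is the one needed for limit theorems on random
graphs from $\G$. Bernardi, Noy and Welsh \cite{BNW} conjectured (\ref{root}) for all proper
minor-closed classes and raised the problem of (\ref{ratio}).

For planar graphs (\ref{root}) was obtained in \cite{MSW}, and the exact asymptotics in \cite{GN}.
For graphs on a fixed surface the two relations are due to McDiarmid \cite{M1} and to Bender, Canfield and
Richmond \cite{BCR}, respectively. McDiarmid \cite{M2} proved smoothness of {\it addable} classes, those whose excluded
minors are all 2-connected. Some other classes are treated in \cite{KM} and \cite{BW}.
The usual argument joins two members of the class by an edge to get (\ref{root}), and then
attaches trees to the vertices to get (\ref{ratio}). In a general class neither operation is allowed.

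Our approach instead resembles that of Braverman \cite{Br}, who proved ratio limit theorems for the supremum of a
L\'evy process without finding the asymptotics of either probability involved. He expands the probabilities
according to the number of jumps and bounds each unwanted term by a term into which further jumps have been inserted.
Only the terms with many jumps survive, and for those the ratio can be estimated directly.
The two problems are related. If $\G$ is closed under disjoint unions, then $a_nx^n$ is, for small $x>0$,
proportional to the distribution of a compound Poisson sum whose jumps are the orders of the components.
For a general class we use two analogues of jumps, small pieces repeated many times and
vertices on long paths of degree two, and we show that one of them is nearly always abundant.

The letter $C$ stands for positive constants, not always the same, that depend only on $\G$ and on the
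parameters shown. A set $K$ of vertices is connected if the induced subgraph $H[K]$ is connected, and $N(K)$ is
the set of vertices outside $K$ with a neighbour in $K$. ``Almost all'' refers to a proportion
tending to one as $n\to\infty$.

\section{Results}

We assume throughout that
\begin{equation}\label{ass}
\mbox{$\G$ is proper and minor-closed, and contains graphs of arbitrarily large order.}
\end{equation}
The last condition only ensures that $a_n$ and $u_n$ are positive. The first theorem solves the problem described above.

\begin{theorem}\label{t:lab}
Under (\ref{ass}) there is a finite limit
$$
\gamma=\lim_{n\to\infty}\frac{a_{n+1}}{a_n}\,.
$$
\end{theorem}

Here $\gamma\ge1$ if $\G$ contains all paths and $\gamma=0$ otherwise, in agreement with \cite{BNW}.
The case $\gamma=0$ corresponds to the light tails of \cite{Br}.

Unlabelled graphs are harder to handle, because different insertions can give isomorphic results. Their smoothness
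is known for subcritical classes \cite{DFKKR}, and the question was raised for surfaces in \cite{BCR}.
As far as we know, it has been open even for addable classes.

\begin{theorem}\label{t:unl}
Under (\ref{ass}) there is a finite limit
$$
\tg=\lim_{n\to\infty}\frac{u_{n+1}}{u_n}\ge1\,.
$$
\end{theorem}

Both proofs use the convergence of the $n$th roots. We establish it first, together with a lower bound.

\begin{theorem}\label{t:root}
Under (\ref{ass}) the limits $\gamma=\lim a_n^{1/n}$ and $\tg=\lim u_n^{1/n}$ exist and are finite, and for large $n$
$$
a_n\ge\gamma^ne^{-C\sqrt n\log n}\,,\qquad u_n\ge\tg^{\,n}e^{-C\sqrt n\log n}\,.
$$
\end{theorem}

The standard consequence of smoothness (see \cite{MSW}, \cite{M2}) now holds with connected excluded minors in
place of 2-connected ones.

\begin{corollary}
Let $\G$ be closed under disjoint unions, let $F_1,\dots,F_r\in\G$ be non-isomorphic connected graphs, and let $Y_i$
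count the components isomorphic to $F_i$ in a uniformly chosen member of $\G$ of order $n$.
In the labelled case with $\gamma>0$, the $Y_i$ converge jointly in law to independent Poisson variables with means
$\gamma^{-|F_i|}/|\Aut F_i|$. In the unlabelled case
$P(Y_i\ge m_i\mbox{ for all }i)\to\tg^{\,-t}$, where $t=\sum m_i|F_i|$.
\end{corollary}

Indeed, the mixed factorial moment of orders $m_i$ equals $(a_{n-t}/a_n)\prod|\Aut F_i|^{-m_i}$ in the first case,
and the probability equals $u_{n-t}/u_n$ in the second.

\section{Auxiliary statements}

We rely on three known theorems. By Robertson and Seymour \cite{RS}, $\G$ is defined by finitely many excluded minors;
let $h\ge3$ bound their orders. By Mader \cite{Ma}, there is an integer $\beta\ge1$ such that every $H\in\G_n$ has
at most $\beta n$ edges. By Alon, Seymour and Thomas \cite{AST}, every $H\in\G_n$ has a {\it separator}: a set of at most
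$h^{3/2}\sqrt n$ vertices whose deletion leaves components of order at most $n/2$.

\subsection{Separators and the proof of Theorem \ref{t:root}}
The first lemma is standard (compare \cite{LT}).

\begin{lemma}\label{l:sep}
Let $H\in\G_n$.

{\rm(a)} For each $0\le p\le n$ the vertices can be partitioned into sets $P,X,Q$, with no edges between $P$ and $Q$,
such that $|P|+|X|=p$ and $|X|\le C\sqrt n$.

{\rm(b)} For each $S\ge1$ one can delete at most $Cn/\sqrt S$ vertices so that all remaining components have order at most $S$.
\end{lemma}

\begin{proof}
(a) List the vertices of a separator first and then the remaining components one after another, ordering each of them by the
same rule. Let $Q$ consist of the last $n-p$ vertices and put $X=N(Q)$. At each level of the recursion at most one
component is divided by $Q$. Hence $|X|\le h^{3/2}\sum_{i\ge0}(n/2^i)^{1/2}$.

(b) Delete separators from components of order greater than $S$ as long as there are any. The treated components with order in
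$(2^iS,2^{i+1}S]$ are disjoint, so together they contribute at most $h^{3/2}n(2^iS)^{-1/2}$ vertices. Sum over $i\ge0$.
\end{proof}

Suppose a graph of order $n$ is the union of several subgraphs whose orders add up to $n+x$. It can be recovered from their disjoint
union by identifying $x$ pairs of vertices. So, given the isomorphism types of the subgraphs, the number of possible types of the graph is
\begin{equation}\label{glue}
\mbox{at most }(n+x)^{2x}.
\end{equation}
Separators were used to bound $a_n$ from above in \cite{DN}. The additional point below is that $p$ may be prescribed.

\begin{proof}[Proof of Theorem \ref{t:root}]
Let $b_n$ be either $a_n$ or $u_n$. Removing a vertex of degree at most $2\beta$ gives
\begin{equation}\label{one}
b_{n+1}\le(n+1)^{2\beta}b_n\,.
\end{equation}
Let $n=p+q$. In Lemma \ref{l:sep}(a) the graph is the union of $H[P\cup X]$ and $H[X\cup Q]$. Therefore
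$$
b_n\le\sum_{x\le\min\{p,\,C\sqrt n\}}n^{2x}\,b_p\,b_{q+x}\,.
$$
For $u_n$ the factor $n^{2x}$ bounds the number of identifications. For $a_n$ we divide
$\binom np\binom px|\G_p||\G_{q+x}|$ by $n!$. Put $\psi(n)=\sqrt n\log n$. By (\ref{one}),
$$
\log b_n\le\log b_p+\log b_q+C_1\psi(n)
$$
for a constant $C_1$. If $p,q\ge n/3$ and $n$ is large, then $\psi(p)+\psi(q)\ge\frac43\psi(n)$. So
$f(n)=\log b_n+3C_1\psi(n)$ satisfies $f(n)\le f(p)+f(q)$ for such $p,q$.

Fix a large $m$. Splitting $k$ into $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$, we get $f(km)\le kf(m)$ by induction.
Using (\ref{one}) between consecutive multiples of $m$, we obtain
$$
\limsup_{n\to\infty}\frac{\log b_n}{n}\le\frac{\log b_m+3C_1\psi(m)}{m}\,.
$$
Thus the upper limit is not $+\infty$ and the stated bounds hold. Letting $m\to\infty$ shows that the limit exists.
\end{proof}

\subsection{Repeated pieces}
Bounds of the next kind are well known (see, for example, \cite{Ga}).

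\begin{lemma}\label{l:nb}
Let $H\in\G$ and let $Z$ be a set of vertices. For any $m$ components $K$ of $H-Z$,
\begin{equation}\label{nb}
\sum|N(K)|\le\beta(|Z|+m)\,.
\end{equation}
At most $|Z|$ components have more than $2\beta$ neighbours, and there are at most $C(|Z|+1)$ distinct sets $N(K)$.
\end{lemma}

\begin{proof}
Contracting each of the $m$ components to a vertex gives (\ref{nb}), which implies the second claim.
For the third, go through the components in turn. Whenever $N(K)$ contains two vertices that are not yet adjacent, contract a
path through $K$ into an edge joining them. The resulting graph on $Z$ is in $\G$, so this happens at most $\beta|Z|$ times.
Every other $N(K)$ is a clique of that graph. Removing vertices of degree at most $2\beta$ one by one, we see that it has at most
$4^\beta|Z|+1$ cliques.
\end{proof}

Consider the subgraph of $H$ induced by the vertices of degree at most $D$. Its components of order at most $D$ are called
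{\it $D$-pieces}. Two disjoint non-adjacent sets are {\it twins} if an automorphism of $H$ interchanges them and fixes all other
vertices. Twins have the same neighbourhood, and the $D$-pieces fall into classes of twins.
We call $H\in\G_n$ {\it $(D,\la)$-repetitive} if, for some $p$, at least $n/D$ of its $D$-pieces have order $p$ and lie
in twin classes with at least $\la$ members.

For the rest of this section we fix an arbitrary function $\la:\mathbf N\to\mathbf N$. Constants may depend on it.

\begin{lemma}\label{l:twin}
For each $s\in\mathbf N$ there are $D$ and $\eta(s)\in(0,1]$ such that the following holds for large $n$. If $H\in\G_n$,
$|Z|\le\eta(s)n$ and $H-Z$ has at least $n/s$ components, then $H$ is $(D,\la(D))$-repetitive.
\end{lemma}

\begin{proof}
Put $D=8s^2+2\beta$. Discard the components of order greater than $2s$; there are fewer than $n/(2s)$ of them. Discard also
those with more than $2\beta$ neighbours. By Lemma \ref{l:nb} the others form at most $C(s)(|Z|+1)$ twin classes.
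Discard the classes with fewer than $\max\{\la(D),D+1\}$ members. If $\eta(s)$ is small and $n$ is large, at least $n/(4s)$
components remain. Their vertices have degree at most $D$ and their neighbours have degree greater than $D$, so they are
$D$-pieces. At least $n/(8s^2)$ of them have the same order.
\end{proof}

\begin{lemma}\label{l:short}
For each $d$ there are $D_0$ and $\eta_0\in(0,\frac12]$ such that the following holds for large $n$.
Let $H\in\G_n$ be a subdivision of a graph $H^\circ$, possibly $H$ itself, and let $Z_0$ be a set of at most $\eta_0n$ vertices of
$H^\circ$. Suppose that the components of $H^\circ-Z_0$ with no path on more than $d$ vertices cover at least $n/4$ vertices.
Then $H$ is $(D,\la(D))$-repetitive for some $D\le D_0$.
\end{lemma}

\begin{proof}
Put $s_d=4d$, choose integers $s_i\ge\max\{s_{i+1},2d/\eta(s_{i+1})\}$ for $i=d-1,\dots,1$, and let
$\eta_0=\frac12\min_i\eta(s_i)$. Take a depth-first search tree in each of the components in question. These trees have at most
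$d$ levels, and every edge of a component joins a vertex to one of its ancestors.

Some level contains at least $n/(4d)$ vertices. So there is a first $i$ such that level $i$ contains at least $n/s_i$ vertices.
Let $Z$ consist of $Z_0$ and the earlier levels. Then $|Z|\le\eta(s_i)n$. The vertices of level $i$ lie in distinct components of
$H^\circ-Z$, and hence of $H-Z$. Apply Lemma \ref{l:twin}.
\end{proof}

\subsection{Threads}
Let $\ell\ge h+2$. A {\it thread} is a path on $\ell$ vertices, each of which has degree two in the whole graph.

\begin{lemma}\label{l:sub}
Subdividing an edge of a thread in a graph $H\in\G$ gives a graph in $\G$.
\end{lemma}

\begin{proof}
The new graph contains a path $v_0,\dots,v_\ell$ of vertices of degree two, and contracting any edge of this path gives a copy of $H$.
Suppose the new graph has an excluded minor, and fix its branch sets. If some $v_i$ is in no branch set, or two consecutive
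$v_i$ are in the same one, then the minor survives one of these contractions, which is impossible. Otherwise
$v_1,\dots,v_{\ell-1}$ are one-point branch sets, although there are at most $h<\ell-1$ branch sets.
\end{proof}

A connected set $K$ is {\it flexible} if there are a tree $T\subset H[K]$ and a set $E$ of edges, one from each vertex of $N(K)$
to $T$, such that $T$ contains a thread of the graph $T\cup E$. To {\it straighten} $K$, delete all edges meeting $K$ except those of
$T\cup E$, and use the vertices of $K$ outside $T$ to subdivide an edge of that thread. By Lemma \ref{l:sub} the result is in $\G$.
In it, $K$ is still connected, has the same neighbourhood, and contains a thread. Edges not meeting $K$ are unchanged.

An {\it $S$-family} is a family of pairwise disjoint and non-adjacent flexible sets, each having at most $S$ vertices, all of degree
at most $S$.

\begin{lemma}\label{l:alt}
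There is $S$ such that, for large $n$, every $H\in\G_n$ either is $(D,\la(D))$-repetitive for some $D\le S$,
or has an $S$-family covering at least $n/4$ vertices.
\end{lemma}

\begin{proof}
{\it Step 1.} Let $K$ be connected and not flexible. Choose one edge from each vertex of $N(K)$ to $K$. Let $B$ consist of the ends
of these edges in $K$ and one arbitrary vertex of $K$, and let $T_K$ be a minimal tree in $H[K]$ containing $B$. Its leaves are in $B$. So at
most $2|B|$ of its vertices are in $B$ or have degree at least three in $T_K$. The others form fewer than $2|B|$ paths, each on fewer than
$\ell$ vertices because $K$ is not flexible. Hence
\begin{equation}\label{TK}
|T_K|\le2\ell\,(|N(K)|+1)\,.
\end{equation}
Moreover, $H[K]-T_K$ has no path on $2\ell+1$ vertices. Otherwise we could join $T_K$ to such a path by a shortest path in $H[K]$ and
continue along its longer half. The enlarged tree would show that $K$ is flexible.

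{\it Step 2.} Take $D_0$ and $\eta_0$ from Lemma \ref{l:short} with $d=2\ell$. Choose $s$ and then $0<\zeta\le\eta(s)$ so that
$$
\zeta+2\ell\Big(\beta\zeta+\frac{\beta+1}{s}\Big)\le\eta_0\,.
$$
Let $S$ be large, and let $Z$ consist of the vertices deleted in Lemma \ref{l:sep}(b) and the vertices of degree greater than $S$.
Then $|Z|\le\zeta n$. If $H-Z$ has at least $n/s$ components, Lemma \ref{l:twin} applies. If its flexible components cover at least $n/4$
vertices, they form the required family. In the remaining case let $Z_0$ be the union of $Z$ and the vertex sets of the trees $T_K$ of all other
components. By (\ref{nb}) and (\ref{TK}), $|Z_0|\le\eta_0n$. What is left of these components covers at least $n/4$
vertices, and Lemma \ref{l:short} applies.
\end{proof}

The next statement is a pattern theorem in the sense of Kesten \cite{Ke}. It takes the place of the theorem on pendant subgraphs in \cite{MSW}.

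\begin{lemma}\label{l:pat}
For $S\ge2$ and $c>0$ there is $\delta>0$ with the following property. The graphs that have an $S$-family of at least $cn$ sets
but fewer than $\delta n$ threads form a vanishing proportion of $\G_n$. The same holds for unlabelled graphs, if one requires
that no automorphism maps a set of the family onto another.
\end{lemma}

\begin{proof}
Put $m=\lceil\delta n\rceil$. For each such $H$ fix a family, choose $m$ of its sets, straighten them, and mark a thread in each.
Call the result $H'$. A thread of $H'$ that is not a thread of $H$ meets $K\cup N(K)$ for a chosen $K$, and a vertex lies on
at most $\ell$ threads. So $H'$ has at most $(1+2S^2\ell)m$ threads.

Given $H'$, there are therefore at most $C(S,\ell)^m$ possibilities for the set of marked threads. A marked thread leaves at most $C(S)$
possibilities for its set $K$, since in $H'$ this set is connected and has at most $S$ vertices, of degree at most $S$.
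Then $N(K)$ is known, and there are at most $C(S)$ possibilities for the edges of $H$ meeting $K$. Thus the proportion in question is at most
$$
C(S,\ell)^m\binom{\lceil cn\rceil}{m}^{-1}\le\Big(\frac{C(S,\ell)\,m}{cn}\Big)^m,
$$
which tends to zero if $\delta$ is small.

In the unlabelled case the extra condition makes the pairs formed by $H$ and the chosen subfamily pairwise non-isomorphic. Each of them is
isomorphic to a pair recovered as above from a fixed representative of the type of $H'$. So the same bound holds.
\end{proof}

\subsection{Comparison of terms}
We now give a comparison that resembles the insertion argument of \cite{Br}. Related reasoning appears in the ratio theorem of
Chung and Erd\H os \cite{CE} and in \cite{BCR}.

\begin{lemma}\label{l:ratio}
Let $b_n^{1/n}\to1/\rho\in(0,\infty)$ and $b_n=\sum_{0\le k,j\le n}b(n,k,j)$, where the terms are non-negative and
\begin{equation}\label{rec}
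(j+1)\,b(n+1,k,j+1)=(j+k)\,b(n,k,j)\,.
\end{equation}
If for some $\delta\in(0,1)$ the terms with $j+k<\delta n$ add up to $o(b_n)$, then $b_{n+1}/b_n\to1/\rho$.
\end{lemma}

\begin{proof}
Let $0<\ep<\min\{\rho,1\}$, $t=\lfloor\ep\delta n/2\rfloor$ and $j+k\ge\delta n$. If $j/(j+k)<\rho-\ep$, then
$$
b(n,k,j)=b(n+t,k,j+t)\prod_{i=0}^{t-1}\frac{j+i+1}{j+i+k}\le b_{n+t}\,(\rho-\ep/2)^t.
$$
If $j/(j+k)>\rho+\ep$, then $j>2t$ and
$$
b(n,k,j)=b(n-t,k,j-t)\prod_{i=1}^{t}\frac{j-i+k}{j-i+1}\le b_{n-t}\,(\rho+\ep/2)^{-t}.
$$
Since $b_{n\pm t}=b_n\rho^{\mp t}e^{o(n)}$, both bounds are exponentially small relative to $b_n$. So the terms with $j+k\ge\delta n$
and $|j/(j+k)-\rho|\le\ep$ add up to $(1-o(1))b_n$. Applying (\ref{rec}) to these terms once in each direction, we get
$$
b_{n+1}\ge\frac{1-o(1)}{\rho+\ep}\,b_n\,,\qquad b_{n-1}\ge(\rho-\ep)(1-o(1))\,b_n\,.
$$
As $\ep$ is arbitrary, the lemma is proved.
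\end{proof}

The vertices of degree two induce a disjoint union of paths and cycles, the cycles being components of the graph.
Those of these paths and cycles that have at least $\ell$ vertices are called {\it chains}.

\section{Proof of Theorem \ref{t:lab}}

\subsection{Some path is not in $\G$}
This case is a counterpart of Proposition 6.1 in \cite{Br}. We show that a typical graph has many isolated vertices.

Fix $M$, $D$ and $\la\ge2$. Let $H\in\G_n$ be $(D,\la)$-repetitive with at most $M$ isolated vertices. Choose one of the
at least $n/D$ pieces $K$ from the definition, and delete all edges meeting it. The resulting graph $H'\in\G_n$ has at most $M+D$ isolated
vertices, so it leaves at most $2^{M+D}$ possibilities for $K$.

The graph $H'$ has at most $C(D)n$ connected sets with at most $D$ vertices, all of degree at most $D$. At least $\la-1$ of them have
the neighbourhood that $K$ had in $H$. So there are at most $C(D)n/\la$ possibilities for that neighbourhood, and then at most $C(D)$ for
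the deleted edges. Hence the graphs $H$ under consideration form a proportion at most $C(D,M)/\la$ of $\G_n$.

Given $\ep>0$, choose $\la(D)$ so that this bound is at most $\ep2^{-D}$. By Lemma \ref{l:short} with $Z_0=\emptyset$, for large $n$ every graph
in $\G_n$ is $(D,\la(D))$-repetitive for some $D$. So the proportion of graphs with at most $M$ isolated vertices is
at most $\ep$. The mean number of isolated vertices therefore tends to infinity. It does not exceed
$n|\G_{n-1}|/|\G_n|=a_{n-1}/a_n$, and thus $a_n/a_{n-1}\to0$.

\subsection{All paths are in $\G$}
Now $a_n\ge1/2$ and $\gamma\ge1$. Put $\ell=h+2$.

{\it Step 1.} Permuting twins shows that a $(D,\la)$-repetitive graph with $\la\ge3$ has at least $(\la/e)^{n/D}$ automorphisms.
So these graphs contribute at most $u_n(e/\la)^{n/D}$ to $a_n$. Since $u_n\le C^n$, we can choose $\la(D)$ so that this is at most $2^{-n}$.
By Lemmas \ref{l:alt} and \ref{l:pat}, there is $\delta>0$ such that almost all graphs in $\G_n$ have at least $\delta n$ threads.

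{\it Step 2.} We show that few of the threads lie in cycle components. For $\ep>0$ the graphs with at least $\ep n$ components contribute to $a_n$ at most
$$
\sum_{q\ge\ep n}\frac1{q!}\sum_{\substack{n_1+\dots+n_q=n\\ n_i\ge1}}a_{n_1}\cdots a_{n_q}\le\frac{C^n}{\lceil\ep n\rceil!}=o(a_n)\,.
$$
Suppose $H$ has fewer than $\ep n$ components and at least $\delta n/2$ edges in cycle components. Delete one of these edges.
It can be restored by naming a component, so such graphs form a proportion at most $2\ep/\delta$ of $\G_n$. A cycle has no more threads than edges, and
$\ep$ is arbitrary. Hence almost all graphs have at least $\delta n/2$ threads outside cycle components.

{\it Step 3.} Let $n!\,b(n,k,j)$ be the number of graphs in $\G_n$ that have exactly $k$ chains which are paths, with $k\ell+j$ vertices
in total. These chains contain $j+k$ subpaths on $\ell$ vertices and $j$ subpaths on $\ell+1$ vertices.

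Take a directed subpath on $\ell$ vertices, subdivide its first edge, and give the new vertex any of the $n+1$ labels, keeping the order of the other labels.
By Lemma \ref{l:sub} we obtain a graph in $\G_{n+1}$ with parameters $k$ and $j+1$, and a directed subpath on $\ell+1$ vertices.
Suppressing the second vertex of this subpath is the inverse operation. So (\ref{rec}) holds. By Step 2 and Theorem \ref{t:root},
Lemma \ref{l:ratio} applies and gives $a_{n+1}/a_n\to\gamma$. \qed

\section{Proof of Theorem \ref{t:unl}}

In this section graphs are counted up to isomorphism, and $\rho=1/\tg\le1$, where $\tg$ is the limit from Theorem \ref{t:root}.

The {\it core} $H^\circ$ of $H$ is obtained by shortening every chain to exactly $\ell$ vertices. Fix a representative of each core.
Then $H$ is described by the function $\omega\ge0$ on the chains of $H^\circ$ that gives the numbers of removed vertices. Two functions give
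isomorphic graphs exactly when an automorphism of $H^\circ$ takes one to the other. By Lemma \ref{l:sub}, every integer function $\omega\ge0$ gives a
graph in $\G$.

\subsection{Graphs with large orbits}
Let $w_L(H)$ be the number of vertices whose orbit under $\Aut H$ has at least $L$ elements.

\begin{lemma}\label{l:sym}
For each $\ep>0$ there is $L$ such that, for all $n$ and $w$, at most
$$
C(\ep)\,e^{2\ep n}\,\tg^{\,n-w/100}
$$
graphs $H\in\G$ of order $n$ satisfy $w_L(H)\ge w$.
\end{lemma}

\begin{proof}
{\it Step 1.} Let $n$ be large, and take $P,X,Q$ from Lemma \ref{l:sep}(a) with $p=\lceil n/2\rceil$. Let $\sigma$ be a uniformly random
automorphism of $H$, and assign to each vertex the interval
$$
I_v=\big[\Pr(\sigma v\in P),\ \Pr(\sigma v\notin Q)\big]\,.
$$
It depends only on the orbit of $v$. The intervals of adjacent vertices intersect, and the lengths of all intervals add up to $|X|$. So there are
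$t_1\in[0.1,0.2]$ and $t_2\in[0.8,0.9]$, each lying in at most $10|X|$ intervals.

Let $Y$ be the set of vertices whose intervals contain $t_1$ or $t_2$. Let $V_1,V_0,V_2$ be the sets of vertices whose intervals lie in $[0,t_1)$, $(t_1,t_2)$, $(t_2,1]$,
respectively. These four sets are invariant under $\Aut H$, and no edge joins two different sets $V_i$. Averaging over $\sigma$ gives
$$
0.8\,|V_1|\le|Q|\,,\qquad0.8\,|V_2|\le|P|\,,\qquad|V_0\cap P|\ge0.1\,|V_0|\,.
$$
Each vertex of $V_0$ is mapped into $Q$ with probability at least $0.1$. So we can fix $\sigma$ for which
$U=\{v\in V_0\cap P:\sigma v\in Q\}$ has at least $|V_0|/100$ elements. The sets $U$ and $\sigma U$ are disjoint, and $N(U)$ is contained in
$B=Y\cup X\cup\sigma^{-1}X$. Hence $H$ is the union of the subgraphs
$$
H_1=H[V_1\cup Y],\quad H_2=H[V_2\cup Y],\quad H_3=H[U\cup B],\quad\sigma H_3,\quad H_4=H[(V_0\cup Y)\setminus(U\cup\sigma U)].
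$$
Their orders $n_i=|H_i|$ satisfy
\begin{equation}\label{sizes}
n_1,n_2\le0.7n\,,\qquad n_1+n_2+2n_3+n_4=n+x\,,\qquad0\le x\le C\sqrt n\,.
\end{equation}
Automorphisms of $H$ restrict to $H_1$ and $H_2$, so
\begin{equation}\label{ww}
w_L(H)\le w_L(H_1)+w_L(H_2)+100n_3\,.
\end{equation}

{\it Step 2.} Let $\Phi_n$ be the sum of $\tg^{\,w_L(H)/100-n}$ over the graphs of order $n$ in $\G$. The type of $H_3$ has to be specified only once.
By (\ref{glue}), (\ref{sizes}) and (\ref{ww}),
$$
\Phi_n\le e^{C\sqrt n\log n}\max\ \Phi_{n_1}\Phi_{n_2}\,(u_{n_3}\rho^{n_3})(u_{n_4}\rho^{n_4})\,,
$$
the maximum being taken subject to (\ref{sizes}). Choose $A=A(\ep)\ge1$ so that $u_m\rho^m\le Ae^{\ep m}$ for all $m\ge0$, and put
$E_n=\log(\Phi_n/A)-\ep n$. For $n<L$ we have $w_L=0$ and $E_n\le0$. If $L$ is large, then for $n\ge L$
$$
E_n\le\max\,(E_{n_1}+E_{n_2})+C(\ep)\sqrt n\log n\,,
$$
where the constant does not depend on $L$.

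We claim that $E_n\le n(\ep-n^{-1/3})$ for $n\ge L$, provided $L$ is large enough. We may assume $(0.7L)^{-1/3}\le\ep$. Whether or not $n_i\ge L$,
induction gives $E_{n_i}\le n_i(\ep-1.1n^{-1/3})$ for $i=1,2$. Therefore
$$
E_n\le(n+C\sqrt n)(\ep-1.1n^{-1/3})+C(\ep)\sqrt n\log n\le n(\ep-n^{-1/3})\,.
$$
Thus $\Phi_n\le Ae^{2\ep n}$ for all $n$, which implies the lemma.
\end{proof}

\subsection{The case $\tg>1$}
Fix $\ell\ge h+2$ so that
\begin{equation}\label{ell}
\rho^{\ell/200}\le\frac{1-\rho}{e}\,.
\end{equation}
Recall that $u_n=\tg^{\,n}e^{o(n)}$.

{\it Step 1: there are many threads.} By Lemma \ref{l:sym}, for each $\alpha>0$ there is $L(\alpha)$ such that $w_{L(\alpha)}<\alpha n$ for almost all graphs.
A $(D,\la)$-repetitive graph has $w_\la\ge n/D$. So Lemma \ref{l:alt} with $\la(D)=L(1/D)$ shows that almost all graphs have
an $S$-family covering at least $n/4$ vertices.

Put $L_1=L(1/20)$. For almost all graphs, at least $n/(5S)$ sets of the family contain a vertex whose orbit has fewer than $L_1$ elements.
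Automorphisms can map such a set onto fewer than $L_1$ sets of the family. Hence there is a subfamily of at least $n/(5SL_1)$ pairwise inequivalent
sets. By Lemma \ref{l:pat}, almost all graphs have at least $\delta n$ threads for some $\delta>0$.

{\it Step 2: there are many chains.} Suppose $H$ has $k\ge1$ chains with $k\ell+j$ vertices in total. The number of such graphs is at most
$u_{n-j}\binom{j+k-1}{j}$. By Step 1 we may assume $k\ell+j\ge\delta n$. If $k\le\delta_1n$ and $\delta_1$ is small, then $j\ge\delta n/2$, and the bound is at most
$$
u_n\,\rho^{\delta n/2}\binom{n}{\lfloor\delta_1n\rfloor}e^{o(n)}.
$$
For small $\delta_1>0$ this is exponentially small relative to $u_n$. So almost all graphs have at least $\delta_1n$ chains.

{\it Step 3: the chains lie in many orbits.} From now on an orbit means an orbit of $\Aut H^\circ$ on the chains.
Take $L$ from Lemma \ref{l:sym} with $\ep=\delta_1/4$. If there are fewer than $k/(2L)$ orbits, then at least $k/2$ chains lie in orbits of size at least $L$,
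and $w_L(H^\circ)\ge k\ell/2$. For a given $k\ge\delta_1n$ the number of such graphs is, by (\ref{ell}), at most
$$
C(\ep)e^{2\ep n}\tg^{\,n}\rho^{k\ell/200}\sum_{j\ge0}\binom{j+k-1}{j}\rho^j
\le C(\ep)\,\tg^{\,n}e^{2\ep n-k}\le C(\ep)\,\tg^{\,n}e^{-\delta_1n/2}.
$$
So almost all graphs have at least $\delta_2n$ orbits, where $\delta_2=\delta_1/(2L)$.

{\it Step 4: many orbits have a unique longest chain.} Call an orbit {\it peaked} if $\omega$ attains its maximum over the orbit at exactly one chain.
Let $m=\lceil\delta_3n\rceil$ with $\delta_3<\delta_2/4$, and suppose $H$ has at least $\delta_2n$ orbits, fewer than $m$ of them peaked.
Choose $m$ of the other orbits and insert one vertex into a longest chain of each. The new graph has order $n+m$, the same core, and fewer than $2m$ peaked
orbits. Together with the set of chosen orbits, all of which are now peaked, it determines $H$. So the number of graphs $H$ is at most
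$$
4^mu_{n+m}\binom{\lceil\delta_2n/2\rceil}{m}^{-1}\le u_n\Big(\frac{8\tg m}{\delta_2n}\Big)^me^{o(n)}.
$$
For small $\delta_3>0$ it follows that almost all graphs have at least $\delta_3n$ peaked orbits.

{\it Step 5.} Define the {\it excess} of a peaked orbit as $\omega_1-\omega_2-1$, where $\omega_1>\omega_2$ are the two largest values of $\omega$ on it.
For a one-element orbit take $\omega_2=-1$. Let $b(n,k,j)$ count the graphs of order $n$ with $k$ peaked orbits and total excess $j$.
Changing the lengths of the longest chains, we can give the excesses arbitrary non-negative values, and this operation commutes with $\Aut H^\circ$. Hence
$$
b(n,k,j)=b(n-j,k,0)\binom{j+k-1}{j}\qquad(k\ge1),
$$
while $b(n,0,j)=0$ for $j>0$. This gives (\ref{rec}). By Step 4 and Lemma \ref{l:ratio}, $u_{n+1}/u_n\to\tg$.

\subsection{The case $\tg=1$}
Exponential estimates say nothing here, and we use the following inequality. Its proof is a form of cycle pointing \cite{BFKV}.
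For ratio limits equal to one in classes built freely from their components, see \cite{BB}.

\begin{lemma}\label{l:polya}
Let a finite group $\Gamma$ act on a set of $k$ points. Let $\Omega$ be an invariant family of non-negative integer functions on this set, closed under
decreasing the values. If $c_j$ is the number of orbits of functions in $\Omega$ with sum $j$, then
$$
jc_j\le k\,(c_0+\dots+c_{j-1})\,.
$$
\end{lemma}

\begin{proof}
By Burnside's lemma, $|\Gamma|jc_j$ counts the quadruples $(\sigma,\omega,y,t)$ in which $\omega\in\Omega$ has sum $j$ and is fixed by $\sigma\in\Gamma$, $y$ is a point, and
$1\le t\le\omega(y)$. Subtract $t$ from $\omega$ on the cycle of $\sigma$ through $y$. The result $\omega'\in\Omega$ is fixed by $\sigma$ and has a smaller sum.
As $j$ is given, $(\sigma,\omega',y)$ determines the quadruple.
\end{proof}

{\it Step 1.} We claim that there is $d_0$ such that no path in a graph from $\G$ contains more than $d_0$ vertices of degree at least three.

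Suppose that a path $P$ contains a large number of them, and choose at each an edge not in $P$. The chosen edges contain a large star or a large matching.
In the case of a star, many of its leaves lie on a subpath of $P$ avoiding its centre. In the case of a matching, either many of its edges leave $P$, or many are chords.
Among many chords, either many span a common edge of $P$, or many span disjoint segments. In the first case keep the part of $P$ on one side of the common edge.
In the second replace the segments by the chords; each segment then leaves a vertex outside the new path and adjacent to it.

So, if the claim fails, for each $m$ there is a path with $m$ edges going from distinct vertices of it to outside vertices, which are all equal or all distinct.
Contract the path to $m$ vertices, and keep only the path, these outside vertices and an arbitrary subset of the $m$ edges.
We get graphs in $\G$ of order $m+1$ or $2m$. The subset is determined by the graph and two marked vertices: the outside vertex and the first vertex of the path,
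or the two ends of the path. So there are at least $2^m/(2m)^2$ isomorphism types. This contradicts $\tg=1$.

{\it Step 2.} Let $v_n$ be the number of graphs of order $n$ in $\G$ without isolated vertices, and let $U_n=v_0+\dots+v_n$. We prove that
\begin{equation}\label{vU}
v_n=o(U_n)\,.
\end{equation}
Only graphs without isolated vertices occur in this step. Fix $\ep>0$ and $\ell\ge\max\{h+2,1/\ep\}$.

First consider graphs whose core has at most $n/2$ vertices. Such a core has $k\le n/(2\ell)$ chains, and $\omega$ has sum $j\ge n/2$.
Apply Lemma \ref{l:polya} and sum over the cores. Since different cores give different graphs, the number of these graphs is at most $U_n/\ell\le\ep U_n$.

For any other graph the core has more than $n/2$ vertices and, by Step 1, no path on more than $(d_0+1)(\ell+3)$ vertices.
Choose even numbers $\la(D)>2D$ with $4D^2/\la(D)\le\ep2^{-D}$. By Lemma \ref{l:short}, for large $n$ the graph is $(D,\la(D))$-repetitive for some $D$,
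with pieces of some order $p\le D$.

Fix $D$ and $p$, and put $\mu=\la(D)/2$. Take all twin classes of $D$-pieces of order $p$ with at least $\mu$ members, and reduce each to exactly $\mu$ members.
There are $k\le n/\mu$ such classes, and $j\ge n/(2D)$ pieces are removed. Since $\mu>D$, the neighbours of these pieces keep degree greater than $D$. So
removing or adding twins above the level $\mu$ does not affect the other pieces or the twin relation.

Consequently, the graphs with a given reduced graph correspond to the orbits of its automorphism group on the functions that assign to each of the $k$ classes its number of additional members.
The functions that give graphs in $\G$ are closed under decreasing the values. By Lemma \ref{l:polya}, summed over the reduced graphs, at most
$4DU_n/\la(D)$ graphs of order $n$ arise for the given $D$ and $p$. Summing over $p$ and $D$, we get $v_n\le2\ep U_n$ for large $n$.
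This proves (\ref{vU}), that is, $U_{n+1}/U_n\to1$.

{\it Step 3.} It remains to compare $U_n$ with $u_n$. Call a graph $H\in\G$ without isolated vertices {\it exceptional} if adding enough isolated vertices takes it out of $\G$.
Then $U_n-u_n$ counts the exceptional graphs of order at most $n$ that leave $\G$ when padded to order $n$.

An exceptional $H$ has a minor $F_0$ obtained from an excluded minor $F$ by deleting some isolated vertices. Take minimal branch sets for $F_0$.
Each is spanned by a tree with at most $h$ leaves. They miss fewer than $h$ vertices of $H$, as otherwise $F$ would be a minor of $H$.
So the vertices of $H$ are covered by at most $h^2+h$ paths. By Step 1, $H$ has a bounded number of vertices of degree at least three. Each end of an edge outside
the covering paths is such a vertex or an end of a covering path. Hence $H$ is a subdivision of a graph of bounded order, and
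$0\le U_n-u_n\le Cn^C$.

If there are infinitely many exceptional graphs, then $\G$ contains all paths and all their disjoint unions. So $u_n$ is at least the number of partitions of $n$,
which grows faster than any power, and $u_n\sim U_n$. If there are finitely many, then $U_n-u_n$ is eventually constant. In that case either
$U_n\to\infty$ and again $u_n\sim U_n$, or $u_n$ is eventually constant. In all cases $u_{n+1}/u_n\to1$. \qed

\section{Some comments}

\subsection{About the proofs}
We never join two members of $\G$, so the connectivity of the excluded minors plays no role. Theorem \ref{t:root} does not use contractions either.
Its proof is valid for every infinite class that is closed under induced subgraphs and has bounded average degree and separators of size $O(\sqrt n)$.
Among the operations that enlarge a graph, the ratio theorems rest on subdivision of a thread, which is available in every minor-closed class by Lemma \ref{l:sub}.

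\subsection{A question}
The lower bound in Theorem \ref{t:root} is weaker than the behaviour seen in examples. For instance, $a_n\gamma^{-n}$ has order $n^{-5/2}$ for forests and
$n^{-7/2}$ for planar graphs \cite{GN}. We do not know whether every class satisfying (\ref{ass}) has $a_n\ge\gamma^nn^{-C}$ for large $n$.

\begin{thebibliography}{99}

\bibitem{AST} N. Alon, P. Seymour and R. Thomas, A separator theorem for nonplanar graphs, {\it J. Amer. Math. Soc.} {\bf 3} (1990), 801--808.

\bibitem{AFS} O. Amini, F. V. Fomin and S. Saurabh, Counting subgraphs via homomorphisms, {\it SIAM J. Discrete Math.} {\bf 26} (2012), 695--717.

\bibitem{BB} J. P. Bell and S. N. Burris, Asymptotics for logical limit laws: when the growth of the components is in an RT class, {\it Trans. Amer. Math. Soc.} {\bf 355} (2003), 3777--3794.

\bibitem{BCR} E. A. Bender, E. R. Canfield and L. B. Richmond, Coefficients of functional compositions often grow smoothly, {\it Electron. J. Combin.} {\bf 15} (2008), R21.

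\bibitem{BNW} O. Bernardi, M. Noy and D. Welsh, Growth constants of minor-closed classes of graphs, {\it J. Combin. Theory Ser. B} {\bf 100} (2010), 468--484.

\bibitem{BFKV} M. Bodirsky, \'E. Fusy, M. Kang and S. Vigerske, Boltzmann samplers, P\'olya theory, and cycle pointing, {\it SIAM J. Comput.} {\bf 40} (2011), 721--769.

\bibitem{BW} M. Bousquet-M\'elou and K. Weller, Asymptotic properties of some minor-closed classes of graphs, {\it Combin. Probab. Comput.} {\bf 23} (2014), 749--795.

\bibitem{Br} M. Braverman, Extremes of L\'evy processes with light tails, arXiv preprint, 2009.

\bibitem{CE} K. L. Chung and P. Erd\H os, Probability limit theorems assuming only the first moment I, {\it Mem. Amer. Math. Soc.} {\bf 6} (1951).

\bibitem{DFKKR} M. Drmota, \'E. Fusy, M. Kang, V. Kraus and J. Ru\'e, Asymptotic study of subcritical graph classes, {\it SIAM J. Discrete Math.} {\bf 25} (2011), 1615--1651.

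\bibitem{DN} Z. Dvo\v r\'ak and S. Norine, Small graph classes and bounded expansion, {\it J. Combin. Theory Ser. B} {\bf 100} (2010), 171--175.

\bibitem{Ga} J. Gajarsk\'y et al., Kernelization using structural parameters on sparse graph classes, {\it J. Comput. System Sci.} {\bf 84} (2017), 219--242.

\bibitem{GN} O. Gim\'enez and M. Noy, Asymptotic enumeration and limit laws of planar graphs, {\it J. Amer. Math. Soc.} {\bf 22} (2009), 309--329.

\bibitem{Ke} H. Kesten, On the number of self-avoiding walks, {\it J. Math. Phys.} {\bf 4} (1963), 960--969.

\bibitem{KM} V. Kurauskas and C. McDiarmid, Random graphs with few disjoint cycles, {\it Combin. Probab. Comput.} {\bf 20} (2011), 763--775.

\bibitem{LT} R. J. Lipton and R. E. Tarjan, Applications of a planar separator theorem, {\it SIAM J. Comput.} {\bf 9} (1980), 615--627.

\bibitem{Ma} W. Mader, Homomorphieeigenschaften und mittlere Kantendichte von Graphen, {\it Math. Ann.} {\bf 174} (1967), 265--268.

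\bibitem{M1} C. McDiarmid, Random graphs on surfaces, {\it J. Combin. Theory Ser. B} {\bf 98} (2008), 778--797.

\bibitem{M2} C. McDiarmid, Random graphs from a minor-closed class, {\it Combin. Probab. Comput.} {\bf 18} (2009), 583--599.

\bibitem{MSW} C. McDiarmid, A. Steger and D. Welsh, Random planar graphs, {\it J. Combin. Theory Ser. B} {\bf 93} (2005), 187--205.

\bibitem{NSTW} S. Norine, P. Seymour, R. Thomas and P. Wollan, Proper minor-closed families are small, {\it J. Combin. Theory Ser. B} {\bf 96} (2006), 754--757.

\bibitem{RS} N. Robertson and P. Seymour, Graph minors XX. Wagner's conjecture, {\it J. Combin. Theory Ser. B} {\bf 92} (2004), 325--357.

\end{thebibliography}

\end{document}
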